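\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\vv}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Hh}{\mathcal H}
\newcommand{\R}{\mathcal R}
\newcommand{\Se}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[A chiral Harish-Chandra isomorphism]{The Harish-Chandra Isomorphism for Chiral Differential Operators on Symmetric Spaces}
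\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lian and Linshaw proposed to study the commutant of a current algebra as the vertex algebra counterpart of a ring of invariant differential operators. We compute this commutant for chiral differential operators on every irreducible symmetric space $G/K$ that carries them. It is the principal $\W$-algebra of the restricted root system, at a level determined by the root multiplicities. The case of a group manifold is the Feigin--Frenkel theorem on the center at the critical level. For each simply laced Lie algebra $\fg$ we obtain a Howe pair consisting of the current algebra of $\fg$ at level $-h^\vee-2$ and its $\W$-algebra at level $-h^\vee+2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\vv$ be a vertex algebra, and let $\Theta\subset\vv$ be the image of a current algebra $V^\kappa(\fg)$. The commutant of $\Theta$ is the space of vectors killed by $\fg[t]$, and we denote it by $\vv^{\Theta_+}$. Lian and Linshaw \cite{LL} proposed to treat it as a ring of invariants. Their model was the ring of invariant differential operators on a $\fg$-module $V$, whose counterpart is the commutant of $\Theta$ in the $\beta\gamma$-system $\Se(V)$.

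They raised three problems. The first is to find generators of $\vv^{\Theta_+}$ and to decide when finitely many suffice. The second is to decide when $\Theta$ and $\vv^{\Theta_+}$ form a {\it Howe pair}, meaning that each is the commutant of the other. The third is to compare the Zhu algebra of $\vv^{\Theta_+}$ with the classical ring. They also pointed to Knop's work \cite{Kn}, in which $V$ is replaced by a $G$-variety.

We work in this wider setting and take the $G$-variety to be a symmetric space. We solve the first and third problems for all irreducible symmetric spaces on which chiral differential operators exist, and the second for the split ones.

\subsection{Symmetric spaces}
Let $G$ be a connected semisimple complex group. Let $\theta$ be an involution of its Lie algebra, with eigenspace decomposition $\fg=\fk\oplus\fp$, and let $K\subset G$ be a closed subgroup with Lie algebra $\fk$. Put $X=G/K$. We assume that $X$ is irreducible as a symmetric space. Thus either $\fg$ is simple, or $\fg=\fk\oplus\fk$ with $\fk$ simple and $X$ is a group manifold.

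Let $\fa\subset\fp$ be a Cartan subspace, of dimension $r$. Let $R\subset\fa^*$ be the restricted root system, $m_\alpha$ the multiplicity of $\alpha\in R$, and $W$ the Weyl group of $R$. Harish-Chandra's theorem identifies the ring $D(X)^G$ of invariant differential operators with $\CC[\fa^*]^W$ \cite{H}. The multiplicities have no effect on the isomorphism class of this ring. In the chiral theory they determine the level.

Let $\fg_X$ be the simple Lie algebra with root system
$$\Sigma=\{2\alpha\ |\ \alpha\in R,\ \tfrac12\alpha\notin R\},$$
and let $h_X^\vee$ be its dual Coxeter number. Put $m=m_\alpha+2m_{2\alpha}$, where $2\alpha$ is a long root of $\Sigma$.

Write $\kappa_\fg$ and $\kappa_\fk$ for the Killing forms. We call $X$ {\it anomaly free} if $\kappa_\fk$ is a multiple of $\kappa_\fg|_\fk$. This condition is necessary for chiral differential operators to exist on $X$. Indeed, their existence forces $ch_2(TX)=0$ \cite{GMS2}, and $ch_2(TX)$ is a nonzero multiple of the Chern--Weil class of $\kappa_\fg|_\fk-\kappa_\fk$. That class vanishes only if the form extends to an invariant form on $\fg$.

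When $X$ is anomaly free, the standard construction recalled in Section 2.2 gives an algebra $\D_X$ of chiral differential operators with a current subalgebra $\Theta$. A group manifold carries a one-parameter family of such algebras, and $\D_X$ is the member at the critical level.

\subsection{Statement of main results}
Let $\W^\ell(\fg_X)$ denote the universal principal $\W$-algebra of level $\ell$.

\begin{thm}\label{main}
Let $X$ be an anomaly free irreducible symmetric space. Then
$$\D_X^{\Theta_+}\ \cong\ \W^\ell(\fg_X),\qquad \ell+h_X^\vee=1-\frac m2 .$$
In particular, $\D_X^{\Theta_+}$ is freely generated by $r$ fields whose weights are the degrees of $W$. The action of zero modes on $\CC[X]$ identifies its Zhu algebra with $D(X)^G$.
\end{thm}

If $X$ is anomaly free, then either $\fk$ is abelian, or $\fk$ is semisimple and all its simple factors have the same ratio of dual Coxeter number to embedding index. Going through Cartan's list gives the following cases. Here {\it split} means that $\fa$ is a Cartan subalgebra of $\fg$.

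\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c|c}
$(\fg,\fk)$ & level of $\Theta$ & $\fg_X$ & $m$ & $\ell+h_X^\vee$\\ \hline
split, of type $A$, $D$, $E$ & $-h^\vee-2$ & $\fg$ & $1$ & $1/2$\\
$(\fk\oplus\fk,\fk)$ & critical & $\fk$ & $2$ & $0$\\
$(\mathfrak{sp}_{4n},\mathfrak{sp}_{2n}\oplus\mathfrak{sp}_{2n})$ & $-2n$ & $\mathfrak{sp}_{2n}$ & $3$ & $-1/2$\\
$(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$, $n\ge2$ & $2-2n$ & $\mathfrak{sl}_n$ & $4$ & $-1$\\
$(E_6,F_4)$ & $-6$ & $\mathfrak{sl}_3$ & $8$ & $-3$\\
$(F_4,\mathfrak{so}_9)$ & $-4$ & $\mathfrak{sl}_2$ & $22$ & $-10$\\
$(\mathfrak{so}_{n+1},\mathfrak{so}_n)$, $n\ge4$ & $-2$ & $\mathfrak{sl}_2$ & $n-1$ & $(3-n)/2$
\end{tabular}
\end{center}

The proof is uniform and makes no use of the table. In the second row, $\D_X^{\Theta_+}$ is the center of the current algebra of $\fk$ at the critical level. Theorem \ref{main} therefore contains the theorem of Feigin and Frenkel \cite{FF}.

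\begin{thm}\label{howe}
Let $\fg$ be simple and simply laced, and let $\theta$ be split. Then
$$\Theta\cong V^{-h^\vee-2}(\fg),\qquad \D_X^{\Theta_+}\cong\W^{-h^\vee+2}(\fg),$$
and these two algebras form a Howe pair inside $\D_X$.
\end{thm}

For $\fg=\mathfrak{sl}_2$ and $K$ connected, $X$ is a generic orbit in the adjoint module, and the level $-4$ is that of the Howe pair found in \cite{LL}. Theorem \ref{main} also has a formulation that does not mention $X$.

\begin{cor}\label{brst}
Let $X$ be anomaly free, and let $\kappa^*$ be the multiple of $\kappa_\fg$ that restricts to $-\kappa_\fk$. Then
$$H^{\frac\infty2+0}\big(\hat\fk,\fk;V^{\kappa^*}(\fg)\big)\cong\W^\ell(\fg_X).$$
In the split case, the degree zero BRST reduction of $V^{2-h^\vee}(\fg)$ by $\fk$ is isomorphic to its Drinfeld--Sokolov reduction.
\end{cor}

For example, the BRST reduction of $V^{-28}(E_8)$ by $\mathfrak{so}_{16}$ is $\W^{-28}(E_8)$ in degree zero.

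\subsection{Earlier work}
The method of \cite{LL} rests on the injection
\begin{equation}\label{Gamma}
\Gamma:gr(\vv^{\Theta_+})\hookrightarrow gr(\vv)^{\fg[t]}.
\end{equation}
Linshaw, Schwarz and Song \cite{LSS}, and then Linshaw and Song \cite{LS}, used it to compute $\Se(V)^{\Theta_+}$ for many sums of standard modules of classical groups. There $\Gamma$ is shown to be onto by lifting classical generators explicitly. Arakawa, Dai and Song \cite{ADS} have recently described BRST reductions geometrically when the action is free outside codimension two.

The results closest to ours are the following. The sphere case of Theorem \ref{main} is consistent with, and close to, the computation of $\Se(\CC^n)^{\mathfrak{so}_n[t]}$ in \cite{LSS} combined with Adamovi\'c's realization of affine $\mathfrak{sl}_2$ \cite{Ad}. The group case is \cite{FF}. Its linear counterpart for square matrices was conjectured in \cite{CGL} and proved in \cite{LS}. Apart from group manifolds, we know of no published computation of $\D_X^{\Theta_+}$ in rank greater than one. We also know of no other realization of $\W$-algebras by reduction along symmetric subalgebras.

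\subsection{Outline of proof}
The main point is that $\Gamma$ is onto, and we prove this without writing down any generator of weight above two. The obstruction to lifting an invariant is a cocycle of the arc group of $G$. Using the Kostant--Rallis section, we show that such a cocycle is trivial once it vanishes on generic stabilizers. We verify that vanishing on the open orbit of a parabolic subgroup, where $\D_X$ is a free field algebra.

The same open orbit gives a chiral Harish-Chandra homomorphism from $\D_X^{\Theta_+}$ to a Heisenberg algebra. It factors through each symmetric space of semisimple rank one attached to a simple root. This places its image in an intersection of Virasoro subalgebras, which is the $\W$-algebra.

Several ideas are borrowed. Eisenbud and Frenkel \cite{EF} used a Kostant section to compute invariants of jets. Frenkel and Teleman \cite{FT} related the center at the critical level to the cohomology of $\fg[t]$. Lemma \ref{par} is a geometric form of semi-infinite parabolic induction \cite{F}. The description of $\W$-algebras by rank one conditions is due to Feigin and Frenkel; see \cite{FBZ}.

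\subsection{Related questions}
We do not decide finite generation of $\Se(V)^{\Theta_+}$ for arbitrary $V$, nor the Howe property for nonsplit $X$. It is natural to ask for Theorem \ref{main} on all smooth affine spherical varieties. The answer must then change. A fiber of the invariant moment map may contain several open orbits, and this creates obstructions that are invisible at the generic point.

\section{Vertex algebras}

\subsection{Filtrations and jets}
Our vertex algebras are graded by weight, $\vv=\bigoplus_{n\ge0}\vv_n$. We write $[v]_0$ for the weight zero component of $v$, and $a\circ_nb=a(n)b$.

They also carry good increasing filtrations $0=\vv_{(-1)}\subset\vv_{(0)}\subset\cdots$, which are compatible with the grading and finite in each weight. This means that $\vv_{(d)}\circ_n\vv_{(e)}$ lies in $\vv_{(d+e)}$, and in $\vv_{(d+e-1)}$ if $n\ge0$. Then $gr(\vv)$ is a $\partial$-ring, that is, a commutative ring with a derivation, and the nonnegative products make it a vertex Poisson algebra. We write $\phi_d:\vv_{(d)}\to gr(\vv)$ for the symbol map.

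We use two facts, both proved by induction on degree. Elements whose symbols generate $gr(\vv)$ as a $\partial$-ring strongly generate $\vv$ \cite[Lemma 3.6]{LL}. A subalgebra of $\vv$ with the same associated graded is all of $\vv$.

For a smooth variety $M$, let $J_nM$ and $JM$ be its jet and arc spaces. The map $J_nM\to M$ is an iterated affine bundle. If $M'\to M$ is smooth, then so is $J_nM'\to J_nM$, and its image consists of the jets centered in the image of $M'$.

If $M$ is affine and Poisson, then $\CC[JM]$ is a vertex Poisson algebra. For $p\in\CC[M]$ and $n\ge0$, the operator $p(n)$ is $t^n$ times the Hamiltonian vector field of $p$, viewed as a vector field on $JM$.

\subsection{Chiral differential operators}
An algebra of {\it chiral differential operators} (CDO) on a smooth affine variety $Y$ is a vertex algebra $\D$ as above, with an isomorphism of vertex Poisson algebras $gr(\D)\cong\CC[JT^*Y]$. Here functions on $Y$ have weight and degree $0$, and vector fields have weight and degree $1$. A CDO localizes to a sheaf on $Y$ \cite{GMS2}.

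We have $\D_0=\CC[Y]$ and $\D_{(0)}=\CC[JY]$. The elements of $\D_1\cap\D_{(0)}$ are the one-forms. For $a\in\D_d$, the zero mode $a(d-1)$ acts on $\CC[Y]$ as a differential operator with principal symbol $\phi_d(a)$.

Suppose that a connected group $H$ acts on $Y$. An {\it action of level $\kappa$} on $\D$ is a homomorphism $V^\kappa(\fh)\to\D$ whose currents $j^\xi\in\D_1$ have as symbols the vector fields $\xi_Y$. Thus $j^\xi\circ_0j^\eta=j^{[\xi,\eta]}$ and $j^\xi\circ_1j^\eta=\kappa(\xi,\eta)$. For a one-form $\omega$,
\begin{equation}\label{forms}
j^\xi\circ_0\omega=\mathrm{Lie}_{\xi_Y}\omega,\qquad j^\xi\circ_1\omega=\omega(\xi_Y).
\end{equation}
The basic example is $\Se(V)$ for an $H$-module $V$, with its quadratic currents of level $-\Tr_V(\xi\eta)$ \cite[Lemma 2.8]{LL}.

For each invariant form $\kappa$ on $\fg$ there is a CDO $\D_G$ on $G$ with commuting left and right actions, of levels $\kappa$ and $\kappa^*=-\kappa-\kappa_\fg$ \cite{AG,GMS1}. The left action of $\fg[t]$ integrates to $JG$. The cohomology $H^\bullet(\fg[t],\fg;\D_G)$ for this action is $V^{\kappa^*}(\fg)$, placed in degree zero.

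Let $X$ be anomaly free. Take $\kappa^*$ as in Corollary \ref{brst}, and put
\begin{equation}\label{B}
B=\kappa^*+\tfrac12\kappa_\fg=-\big(\kappa+\tfrac12\kappa_\fg\big).
\end{equation}
Let $C(\D_G)$ be the relative BRST complex for the right action of $\hat\fk$. It is the space of $K$-invariants in the tensor product of $\D_G$ with the ghost algebra of $\fk$ generated by $b$ and $\partial c$. We define $\D_X=H^0(C(\D_G))$; compare \cite{GMS1,Ch}.

\begin{lem}\label{exist}
The cohomology of $C(\D_G)$ lies in degree zero. The algebra $\D_X$ is a CDO on $X$ with an action of level $\kappa$, and the action of $\fg[t]$ integrates to $JG$.
\end{lem}
\begin{proof}
Give $b$ degree $1$ and $c$ degree $0$. The associated graded complex is the classical BRST complex for the action of $JK$ on $JT^*G$. The moment map $T^*G\to\fk^*$ is smooth, so the Koszul part of the differential resolves $\CC[JE]$, where $E$ is the zero fiber. Since $JE\to JT^*X$ is a principal $JK$-bundle over an affine scheme, the remaining cohomology is $\CC[JT^*X]$, in degree zero. The filtration is finite in each weight, so $gr(\D_X)=\CC[JT^*X]$. The left currents and the left action of $JG$ commute with the differential.
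\end{proof}

\subsection{$\W$-algebras}
Let $\Sigma\subset\fa^*$ be an irreducible reduced root system with simple roots $\sigma_1,\dots,\sigma_r$, simple reflections $s_i$, and Weyl group $W$. Identify $\fa$ with $\fa^*$ by the invariant form for which long roots have square length $2$. Let $\rho_\Sigma$ and $\rho_\Sigma^\vee$ be the half sums of the positive roots and coroots, and put $\fc=\fa/W$.

For $\psi\in\CC$, let $\Hh^\psi$ be the Heisenberg algebra with generators $h^\xi$, $\xi\in\fa$, and
$$h^\xi(z)h^\eta(w)\sim\psi(\xi,\eta)(z-w)^{-2}.$$
Filter it by polynomial degree, so that $gr(\Hh^\psi)=\CC[J\fa]$. With $\xi_1,\dots,\xi_r$ an orthonormal basis, put
\begin{equation}\label{T}
T^\psi=\frac12\sum_k:h^{\xi_k}h^{\xi_k}:\ -\ \partial h^{\rho_\Sigma-\psi\rho_\Sigma^\vee}.
\end{equation}
Let $\Hh_i^\psi$ be the subalgebra generated by $T^\psi$ and the $h^\xi$ with $\sigma_i(\xi)=0$. For $\psi\ne0$ it is the tensor product of a Virasoro algebra and a Heisenberg algebra, and for $\psi=0$ it is commutative. So these elements strongly generate it, and $gr(\Hh_i^\psi)=\CC[J(\fa/s_i)]$.

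Let $\W^\ell$ be the principal $\W$-algebra of $\Sigma$ at the level with $\ell+h^\vee=\psi$. We use the following facts about the Miura map $\W^\ell\to\Hh^\psi$; see \cite[\S15.4]{FBZ}, \cite{Ar} and \cite{ACL}. It is injective for every $\psi$. Its image is freely generated by $r$ elements, which depend polynomially on $\psi$ and whose symbols are basic invariants of $W$. For generic $\psi$ the image is $\bigcap_i\Hh_i^\psi$.

The next lemma extends the last fact to all $\psi$. We include a proof for completeness; compare \cite{BFN}.

\begin{lem}\label{W}
For every $\psi$ we have $\W^\ell=\bigcap_i\Hh_i^\psi$ and $gr(\W^\ell)=\CC[J\fc]$.
\end{lem}
\begin{proof}
The ordered monomials in the generators of $\Hh_i^\psi$ and their derivatives depend polynomially on $\psi$. They are linearly independent for each $\psi$, because their symbols are. Hence the condition that a generator of $\W^\ell$ lie in $\Hh_i^\psi$ is closed in $\psi$, and so it holds for all $\psi$. We obtain
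$$\CC[J\fc]\subset gr(\W^\ell)\subset gr\Big(\bigcap_i\Hh_i^\psi\Big)\subset\bigcap_i\CC[J(\fa/s_i)].$$

Let $F$ lie in the last intersection, and let $n$ be its order. Then $F$ is $W$-invariant, so it descends to a function on the $n$-jets of $\fc$ centered off the discriminant. Each component of the discriminant is the image of a wall $\sigma_i=0$, and $\fa/s_i\to\fc$ is \'etale at the generic point of that wall. So the descended function has no pole along any divisor of $J_n\fc$, and $F\in\CC[J\fc]$. All four rings therefore coincide.
\end{proof}

\section{Lifting invariants}
This section contains two tools, neither of which is specific to symmetric spaces.

\subsection{Kostant sections}
Let a linear algebraic group $H$ act on a smooth irreducible affine variety $M$, and let $\pi:M\to\fc$ be an invariant morphism to an affine space.

\begin{defn}
A section $s$ of $\pi$ is a slice if the action map $H\times\fc\to M$, $(g,c)\mapsto gs(c)$, is smooth. It is a Kostant section if in addition the complement of the open set $M^\circ=Hs(\fc)$ has codimension at least two.
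\end{defn}

A cocycle of $J_nH$ with values in $\CC[J_nM]$ is a regular function $\chi(g,v)$ on $J_nH\times J_nM$ satisfying
\begin{equation}\label{cocycle}
\chi(gg',v)=\chi(g,v)+\chi(g',g^{-1}v).
\end{equation}
For fixed $v$, it restricts to a homomorphism $\chi_v$ from the stabilizer of $v$ to the additive group. Such a homomorphism is zero as soon as its differential is. By \eqref{cocycle}, $\chi_{gv}(gg'g^{-1})=\chi_v(g')$.

\begin{lem}\label{descent}
(1) If a slice exists, then $\CC[JM]^{JH}=\CC[J\fc]$.

(2) Suppose that a Kostant section exists. Let $\chi$ be a cocycle, and suppose that $\chi_v=0$ for a set of points $v\in J_nM^\circ$ whose image contains a dense open subset of $J_n\fc$. Then there is $f\in\CC[J_nM]$ with $\chi(g,v)=f(v)-f(g^{-1}v)$.
\end{lem}
\begin{proof}
The map $J_nH\times J_n\fc\to J_nM^\circ$ is smooth and surjective. An invariant function $F$ therefore agrees with $F\circ s\circ\pi$ on the dense set $J_nM^\circ$. This proves (1).

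For (2), let $S=\{(g,c)\,|\,gs(c)=s(c)\}$. This is the base change of the action map along $s$, so it is smooth over $\fc$. Hence $J_nS$ is smooth over $J_n\fc$, and its fiber over $c$ is the stabilizer of $s(c)$. Each $v\in J_nM^\circ$ is conjugate to $s(\pi(v))$. So the function $\chi(g,s(c))$ on $J_nS$ vanishes over a dense open subset of $J_n\fc$. Since $J_nS$ is reduced and maps openly to $J_n\fc$, this function is zero.

Now put $F(g,c)=\chi(g,gs(c))$. If $g'$ fixes $s(c)$, then \eqref{cocycle} gives $F(gg',c)=F(g,c)$. By descent along the action map, there is a regular function $f$ on $J_nM^\circ$ with $f(gs(c))=F(g,c)$. The complement of $J_nM^\circ$ has codimension at least two, so $f$ extends to $J_nM$. For $v=g's(c)$, equation \eqref{cocycle} reads $f(gv)=\chi(g,gv)+f(v)$, which is the claim.
\end{proof}

\subsection{Parabolic reduction}
Let $H$ be connected and reductive, and let $\D$ be a CDO on an $H$-variety $Y$ with an action of level $\kappa$. Let $P=LU$ be a parabolic subgroup. Suppose that $Z\subset Y$ is an $L$-stable smooth affine subvariety such that $U\times Z\to Y$ is an isomorphism onto an open set $Y^\circ$. Let $\D^\circ$ be the restriction of $\D$ to $Y^\circ$.

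We regard functions on $Z$ as $U$-invariant functions on $Y^\circ$. We regard $T^*Z$ as the set of covectors at points of $Z$ that vanish on the $U$-orbits.

\begin{lem}\label{par}
There is a CDO $\D'$ on $Z$, with an action of $L$ whose level $\kappa'$ satisfies
$$\kappa'+\tfrac12\kappa_\fl=(\kappa+\tfrac12\kappa_\fh)|_\fl,$$
and there is a homomorphism $\res:(\D^\circ)^{\fu[t]}\to\D'$ preserving weights and filtrations. They have the following properties.
\begin{enumerate}
\item $\res$ commutes with $\fl[t]$.
\item On symbols, $\res$ is restriction to $JT^*Z$.
\item $[a(z)f]_0=[\res(a)(z)f]_0$ for all $f\in\CC[JZ]$.
\item If $a\in\D^\circ$ and $\fu[t]a\subset\D^\circ_{(e)}$, then $a\in(\D^\circ)^{\fu[t]}+\D^\circ_{(e)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\B\subset\D^\circ$ be the subalgebra generated by $\CC[U]$ and the currents $j^\xi$, $\xi\in\fu$. Since $\kappa(\fl+\fu,\fu)=0$, these elements strongly generate $\B$, and $\B$ is stable under $\fl[t]$. Thus $\B$ is a CDO on $U$.

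Choose a central cocharacter of $L$ with positive eigenvalues on $\fu$. It defines a grading of $\B$, which we call charge. Functions and one-forms on $U$ have charge at most $0$. Hence
\begin{equation}\label{charge}
\text{a function or one-form in $\B$ of positive charge is zero.}
\end{equation}

Let $y_k$ be homogeneous exponential coordinates on $U$, and let $\beta_k\in\B_1$ be homogeneous lifts of $\partial/\partial y_k$. Each $\beta_k$ has positive charge. The products $\beta_k\circ_1\beta_l$ and $\beta_k\circ_0\beta_l$ are a function and a one-form, so they vanish by \eqref{charge}. Therefore $\B$ is the $\beta\gamma$-system generated by the $\beta_k$ and $y_k$.

Let $\D'$ be the commutant of $\B$ in $\D^\circ$. Its symbols lie in $\CC[JT^*Z]$, and we claim that they exhaust this ring. The modes of $\beta_k$ and $y_k$ fall into pairs consisting of a creation operator $x$ and an annihilation operator $\delta$ with $[\delta,x]=1$. Each $\delta$ is locally nilpotent, and only finitely many act nontrivially on a given weight space. The operator $\sum_p(-1)^px^p\delta^p/p!$ projects onto $\ker\delta$. It preserves the filtration, and on symbols it sets $x$ equal to zero. The product of these projections turns any lift of an element of $\CC[JT^*Z]$ into a lift lying in $\D'$. This proves the claim. Hence $\D'$ is a CDO on $Z$, and $\D^\circ=\B\otimes\D'$ as filtered vertex algebras.

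The group $L$ acts linearly on the coordinates $y_k$. Let $j_U^\xi\in\B$, $\xi\in\fl$, be the corresponding quadratic currents. Their level is $-\frac12(\kappa_\fh-\kappa_\fl)$. The difference $j'^{\xi}=j^\xi-j_U^\xi$ commutes with the $y_k$. Its nonnegative products with $\beta_k$ are functions or one-forms in $\B$ of positive charge, so they vanish. Thus $j'^\xi\in\D'$, and these currents give an action of the stated level.

Put $\R=\B^{\fu[t]}$, so that $(\D^\circ)^{\fu[t]}=\R\otimes\D'$. The symbols of $\R$ lie in $\CC[JT^*U]^{JU}$. This $\partial$-ring is generated by the invariant vector fields, which have positive charge and weight one. So $\R=\CC\oplus\R_+$, where $\R_+$ is the part of positive charge. It is an ideal, and it has no component of weight zero. Define $\res$ to be the quotient map by $\R_+\otimes\D'$.

For $n\ge0$, the operator $j_U^\xi(n)$ preserves $\R$ and the charge, and it kills $1$. This gives (1). Functions on $JT^*U$ of positive charge vanish at the constant arc at the zero covector over $1\in U$. This gives (2). For $b\in\R_+$ and $d\in\D'$ we have $(b\otimes d)(z)f=b(z)1\otimes d(z)f$, which has no component of weight zero. This gives (3).

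Finally, $\fu[t]$ acts locally nilpotently on $\D^\circ$, so the action integrates to $JU$. Each $\D^\circ_{(d)}/\D^\circ_{(d-1)}$ is the tensor product of $\CC[JU]$ with a trivial module. Hence $H^1(JU,\D^\circ_{(e)})=0$, which gives (4).
\end{proof}

\section{The computation of $\D_X^{\Theta_+}$}
In this section we prove the results of Section 1.2. We write $\C=\D_X^{\Theta_+}$, and we let $x\in X$ be the base point. Let $(\ ,\ )$ be the multiple of $\kappa_\fg$ for which the long roots of $\Sigma$ have square length $2$. Define $\psi$ by $B=\psi(\ ,\ )$, where $B$ is the form \eqref{B}.

Let $\fm$ be the centralizer of $\fa$ in $\fk$. Fix simple restricted roots $\alpha_1,\dots,\alpha_r$, so that $\sigma_i=2\alpha_i$ are simple roots of $\Sigma$. Put $\fn=\bigoplus_{\alpha>0}\fg_\alpha$ and $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$.

\subsection{The level}

\begin{lem}\label{level}
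We have $\psi=1-m/2$ and $\rho=\rho_\Sigma-\psi\rho_\Sigma^\vee$.
\end{lem}
\begin{proof}
For $\xi\in\fk$, the definition of $\kappa^*$ gives
$$B(\xi,\xi)=\tfrac12\kappa_\fg(\xi,\xi)-\kappa_\fk(\xi,\xi)=-\tfrac12\Tr_\fg\big(\theta\,(\ad\xi)^2\big).$$
Let $\alpha$ be an indivisible restricted root. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e\in\fg_\alpha$, $f=-\theta e$ and $h=\alpha^\vee$. Take $\xi=e-f$, so that $B(\xi,\xi)=-B(h,h)$.

The operator $\theta(\ad\xi)^2$ maps $\fg_\beta$ into $\fg_{-\beta}+\fg_{-\beta+2\alpha}+\fg_{-\beta-2\alpha}$. So we may compute its trace on $\bigoplus_{k\in\mathbb Z}\fg_{k\alpha}$. Decompose this space into irreducible $\mathfrak{sl}_2$-modules, each generated by a $\theta$-eigenvector in $\fm\oplus\fa$. There are $m_{2\alpha}$ summands of dimension five and $m_\alpha-m_{2\alpha}$ of dimension three, and the others are trivial.

Consider a summand of dimension $2p+1$, generated by $v$ with $\theta v=\epsilon v$. The diagonal entry of $\theta(\ad\xi)^2$ at $v$ is $-2\epsilon p(p+1)$. The entries at $[e,v]$ and $[f,v]$ are each $-\epsilon p(p+1)$, and all others are zero. So the trace on this summand is $-4\epsilon p(p+1)$.

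We have $\epsilon=-1$ exactly when $v\in\fa$. The only nontrivial summand of this kind is the span of $e,h,f$. The total trace is therefore
$$8-8(m_\alpha-m_{2\alpha}-1)-24m_{2\alpha}=8(2-m_\alpha-2m_{2\alpha}).$$
For $\sigma=2\alpha$ we have $\sigma^\vee=h/2$, so
\begin{equation}\label{mult}
\psi(\sigma^\vee,\sigma^\vee)=2-m_\alpha-2m_{2\alpha}.
\end{equation}
Taking $\sigma$ long gives the first assertion. If $\alpha$ is simple, then $\rho(h)=m_\alpha+2m_{2\alpha}$. So \eqref{mult} gives $\rho(\sigma^\vee)=1-\frac\psi2(\sigma^\vee,\sigma^\vee)$, which is the second assertion.
\end{proof}

\subsection{Classical invariants}
We identify $T_xX$ with $\fp$ by $\xi\mapsto\xi_X(x)$, and $\fp^*$ with $\fp$ by the form. Then $M=T^*X=G\times^K\fp$. An element of $\fp$ is {\it regular} if its $K$-orbit has codimension $r$. We need the following results of Kostant and Rallis \cite[Theorems 9--13]{KR}, which hold for any reductive Lie algebra with an involution.

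\begin{thm}\label{KR}
Restriction gives $\CC[\fp]^K\cong\CC[\fa]^W$. The resulting map $\pi:\fp\to\fc$ has equidimensional fibers, and it has a section $s$ whose values are regular. In each fiber the regular elements are dense, and they form one orbit of the group of inner automorphisms commuting with $\theta$. The fiber through a regular element of $\fa$ is a single $K$-orbit.
\end{thm}

At $v=s(c)$, the space $[\fk,v]$ has codimension $r$ and is killed by $d\pi$, so it is complementary to the tangent space of $s(\fc)$. Hence $s$ is a slice for the action of $G$ on $M$. By Lemma \ref{descent}(1),
\begin{equation}\label{upper}
gr(\C)\subset\CC[JM]^{JG}=\CC[J\fc].
\end{equation}
If $K$ is the full normalizer of $\fk$ in $G$, then $Ks(\fc)$ is the whole regular locus of $\fp$. Its complement misses the generic fibers of $\pi$ and is nowhere dense in the others. In that case $s$ is a Kostant section.

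\subsection{The Harish-Chandra homomorphism}
Let $L_0$ be the centralizer of $\fa$ in $G$. For $1\le i\le r$, let $L_i$ be the centralizer of $\ker\alpha_i\subset\fa$. For $0\le i\le r$, let $P_i=L_iU_i$ be the parabolic subgroup with Levi factor $L_i$ whose Lie algebra contains $\fn$. Put $Z_i=L_ix$.

Since $\theta$ carries $P_i$ to the opposite parabolic, we have $P_i\cap K=L_i\cap K$ and $\fg=\fl_i+\fu_i+\fk$. So $U_i\times Z_i\to X$ is an open embedding, and $T_x^*Z_i=\fp\cap\fl_i$. In the same way, $(U_0\cap L_i)\times Z_0$ is open in $Z_i$. The variety $Z_0$ is a torus with Lie algebra $\fa$, on which $\fm$ acts trivially.

\begin{lem}\label{heis}
Let $\D'$ be any CDO on $Z_i$ with an action of $L_i$ whose level satisfies $\kappa'+\frac12\kappa_{\fl_i}=-B|_{\fl_i}$.
\begin{enumerate}
\item For $\xi\in\fa$ central in $\fl_i$, there is an $\fl_i[t]$-invariant element $h^\xi\in\D'_1$ with the same symbol as $j^\xi$.
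\item If $i=0$, then $j^\eta=0$ for all $\eta\in\fm$. Moreover, $(\D')^{\fl_0[t]}$ is the algebra $\Hh^\psi$ generated by the $h^\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
The linear form $B(\xi,\cdot)$ on $\fl_i$ is invariant and vanishes on $\fl_i\cap\fk$. So there is an invariant one-form $\omega^\xi$ on $Z_i$ with $\omega^\xi(\eta_{Z_i})=B(\xi,\eta)$ for all $\eta\in\fl_i$. Since $\kappa'(\xi,\eta)=-B(\xi,\eta)$, formula \eqref{forms} shows that $h^\xi=j^\xi+\omega^\xi$ is invariant. It also shows that $h^\xi\circ_1h^{\xi'}=B(\xi,\xi')$ and $h^\xi\circ_0h^{\xi'}=0$.

Let $i=0$ and $\eta\in\fm$. Then $j^\eta$ has zero symbol, so it is a one-form. Its value on $\xi_{Z_0}$, for $\xi\in\fa$, is $\kappa'(\xi,\eta)=0$. Hence $j^\eta=0$. Finally, the symbols of invariant elements lie in $\CC[JT^*Z_0]^{JL_0}=\CC[J\fa]$, and the $h^\xi$ generate this $\partial$-ring.
\end{proof}

Apply Lemma \ref{par} to $Z_0\subset X$. By \eqref{B} and Lemma \ref{heis}, we obtain a homomorphism
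$$\gamma:\C\to\Hh^\psi .$$
On symbols it is the inclusion $\CC[J\fc]\subset\CC[J\fa]$, so it is injective by \eqref{upper}. We now characterize $\gamma$ by its effect on highest weight functions.

Let $\Lambda\subset\fa^*$ be the set of $\lambda$ for which $\CC[X]$ contains an $\fn$-invariant function $e^\lambda$ of $\fa$-weight $\lambda$ with $e^\lambda(x)=1$. By the Cartan--Helgason theorem \cite{H}, $\Lambda$ is Zariski dense in $\fa^*$. For $\lambda_1,\dots,\lambda_p\in\Lambda$, put
$$E=e^{\lambda_1}(w_1)\cdots e^{\lambda_p}(w_p)1,\qquad u(z)=\sum_k\frac{\lambda_k}{z-w_k},$$
where $u$ is expanded in nonnegative powers of the $w_k$. An element $h\in\Hh^\psi$ is a polynomial in the $h^\xi$ and their derivatives. Let $h[u]$ be the result of substituting $u(z)(\xi)$ for $h^\xi$.

\begin{lem}\label{formula}
For $a\in\C$, the element $\gamma(a)$ is the unique $h\in\Hh^\psi$ such that
\begin{equation}\label{hc}
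[a(z)E]_0=h[u]\,e^{\lambda_1+\dots+\lambda_p}
\end{equation}
for all $p$ and all $\lambda_1,\dots,\lambda_p\in\Lambda$.
\end{lem}
\begin{proof}
Work in any CDO on $Z_0$ as in Lemma \ref{heis}. The field $h(z)$ is a normally ordered polynomial in the $h^\xi(z)$. Creation operators cannot contribute to weight zero. For $n\ge0$ we have $[h^\xi(n),e^\lambda(w)]=\lambda(\xi)w^ne^\lambda(w)$. Hence
\begin{equation}\label{free}
[h(z)E]_0=h[u]\,e^{\lambda_1+\dots+\lambda_p}.
\end{equation}
Together with Lemma \ref{par}(3), this gives \eqref{hc} for $h=\gamma(a)$.

Suppose that $h[u]=0$ for all choices. By density this holds for arbitrary $\lambda_k\in\fa^*$. The jets at $z$ of the functions $u$ then fill all of $J_n\fa^*$, for each $n$. So $h=0$.
\end{proof}

\subsection{Surjectivity of $\Gamma$}

\begin{thm}\label{onto}
We have $gr(\C)=\CC[J\fc]$.
\end{thm}
\begin{proof}
Let $\bar K$ be the normalizer of $\fk$. The inclusion of BRST complexes gives a map $\D_{G/\bar K}\to\D_X$, which preserves the currents and is pullback on symbols. So we may assume that $K=\bar K$. Then $M$ has a Kostant section.

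Let $F\in\CC[J\fc]$ be homogeneous of degree $d$, and choose $a\in(\D_X)_{(d)}$ with symbol $F$. Then
\begin{equation}\label{approx}
\fg[t]a\subset(\D_X)_{(e)}
\end{equation}
for $e=d-1$. We show that if \eqref{approx} holds for some $0\le e<d$, then it holds for $e-1$ after changing $a$ by an element of $(\D_X)_{(e)}$. This will prove the theorem.

The function $\chi(g,v)=\phi_e(ga-a)(v)$ is a cocycle, and it is defined on $J_nG\times J_nM$ for some $n$. Let $v$ be a jet in $\fa\subset T_x^*X$, centered at a regular element. Such jets lie in $J_nM^\circ$, and they cover a dense open subset of $J_n\fc$. The stabilizer of $v$ has Lie algebra $\fm[t]/t^{n+1}$. We claim that $\chi_v=0$. Extending $v$ to an arc in $\fa$, we must show that
\begin{equation}\label{vanish}
\phi_e\big(j^\eta(k)a\big)(v)=0\qquad(\eta\in\fm,\ k\ge0).
\end{equation}

Restrict to the open set $U_0\times Z_0$. By Lemma \ref{par}(4), we can write $a=a'+a''$, where $a'$ is $\fn[t]$-invariant and $a''$ has degree at most $e$. Then $j^\eta(k)a'$ and $j^\eta(k)a''$ both have degree at most $e$, and we evaluate their symbols separately.

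The symbol $\phi_e(j^\eta(k)a'')$ is the derivative of $\phi_e(a'')$ along the vector field $\eta t^k$. This field vanishes at $v$, so the symbol does too.

The element $j^\eta(k)a'$ is $\fn[t]$-invariant, and $v$ lies in $JT^*Z_0$. By Lemma \ref{par}(1) and (2), the value of its symbol at $v$ equals that of $\phi_e\big(j^\eta(k)\res(a')\big)$, computed in the CDO on $Z_0$. There the current $j^\eta$ is zero, by Lemma \ref{heis}(2). This proves \eqref{vanish}.

By Lemma \ref{descent}(2), there is a function $f$ with $\phi_e(ga-a)=f-gf$. We may replace $f$ by its component of degree $e$. Adding a lift of $f$ to $a$ lowers $e$ in \eqref{approx}.
\end{proof}

In particular, $\C$ contains an element $T$ of weight two whose symbol is the quadratic form $\frac12(v,v)$ on $\fp$.

\begin{lem}\label{vir}
We have $\gamma(T)=T^\psi$.
\end{lem}
\begin{proof}
By its weight and symbol, $\gamma(T)=\frac12\sum_k:h^{\xi_k}h^{\xi_k}:+\,\partial h^\nu$ for some $\nu\in\fa$. Take $p=1$ and $w_1=0$ in \eqref{hc}. This gives
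$$T(1)e^\lambda=\big(\tfrac12(\lambda,\lambda)-\lambda(\nu)\big)e^\lambda .$$
The operator $T(1)$ on $\CC[X]$ is invariant and kills $1$, and it has the same principal symbol as half the Casimir operator. Since $\fp^K=0$, there are no nonzero invariant vector fields on $X$. So the two operators are equal. Half the Casimir operator acts on $e^\lambda$ by $\frac12(\lambda,\lambda+2\rho)$. Hence $\nu=-\rho$, and Lemma \ref{level} gives the result.
\end{proof}

\subsection{Reduction to rank one}

\begin{lem}\label{rankone}
For $1\le i\le r$ we have $\gamma(\C)\subset\Hh_i^\psi$.
\end{lem}
\begin{proof}
Apply Lemma \ref{par} to $Z_i\subset X$. We obtain a CDO on $Z_i$, its algebra $\C_i$ of $\fl_i[t]$-invariants, and a homomorphism $\res_i:\C\to\C_i$.

Apply the lemma again, to $Z_0\subset Z_i$. The level is still as in Lemma \ref{heis}, so we obtain a homomorphism $\gamma_i:\C_i\to\Hh^\psi$. The functions $e^\lambda$ are invariant under both $U_i$ and $U_0\cap L_i$. Using Lemma \ref{par}(3) twice, and then \eqref{free}, we see that $h=\gamma_i(\res_ia)$ satisfies \eqref{hc}. By Lemma \ref{formula}, $\gamma=\gamma_i\circ\res_i$.

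The pair $(\fl_i,\theta)$ has Cartan subspace $\fa$ and Weyl group $\{1,s_i\}$. Theorem \ref{KR} gives a slice for $T^*Z_i$, so Lemma \ref{descent}(1) gives
$$gr(\C_i)\subset\CC[J(\fa/s_i)].$$
This $\partial$-ring is generated by the linear functions $\xi\in\ker\alpha_i$ and the quadratic form. These are the symbols of the elements $h^\xi$ of Lemma \ref{heis}(1) and of $\res_i(T)$. So those elements strongly generate $\C_i$.

An element of weight one in $\Hh^\psi$ is determined by its symbol, so $\gamma_i(h^\xi)=h^\xi$. Also $\gamma_i(\res_iT)=T^\psi$ by Lemma \ref{vir}. Thus $\gamma_i(\C_i)=\Hh_i^\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{rankone} and \ref{W}, $\gamma$ embeds $\C$ in $\W^\ell(\fg_X)$, where $\ell+h_X^\vee=\psi$. Both algebras have associated graded $\CC[J\fc]$, by Theorem \ref{onto} and Lemma \ref{W}. So $\gamma$ is an isomorphism onto $\W^\ell(\fg_X)$. Lemma \ref{level} gives the value of $\psi$.

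Let $a_1,\dots,a_r\in\C$ be homogeneous lifts of basic invariants of $W$. They freely generate $\C$, so the Zhu algebra of $\C$ is spanned by ordered monomials in their classes. Their zero modes are invariant differential operators on $X$, whose symbols freely generate $gr\,D(X)^G=\CC[\fc]$. The ordered monomials therefore map to a basis of $D(X)^G$.
\end{proof}

\subsection{Howe pairs}

\begin{proof}[Proof of Theorem \ref{howe}]
Here $\fm=0$, $R$ is the root system of $\fg$, and all $m_\alpha$ equal $1$. Let $(\ ,\ )'$ be the form for which the roots in $R$ have square length $2$. By \eqref{mult}, $B=2(\ ,\ )'$. So $\Theta$ has level $-h^\vee-2$, by \eqref{B}.

Apply Lemma \ref{W} to the root system $R$ with simple roots $-\alpha_i$, at shifted level $2$. The Heisenberg algebra is unchanged. The vector occurring in \eqref{T} becomes $-\rho+2\rho=\rho$, so the element \eqref{T} is only rescaled. The subalgebras $\Hh_i^\psi$ are therefore the same as before, and $\C\cong\W^{-h^\vee+2}(\fg)$. This is an instance of Feigin--Frenkel duality.

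Let $\mu:M\to\fg$ be the moment map, $\mu[g,v]=gv$, and let $M^\circ=Gs(\fc)$. The points of $M^\circ$ have finite stabilizers, so $\mu$ is smooth on $M^\circ$. Each $v=s(c)$ has centralizer of dimension $r$ in $\fg$, because $\dim\fp-\dim\fp^v=\dim\fk-\dim\fk^v$ and $\fk^v=0$. Since $\fc=\fg/\!/G$, it follows that $\mu$ maps $M^\circ$ onto the regular locus $\fg^{reg}$. In particular $\mu^*:\CC[J\fg]\to\CC[JM]$ is injective. Hence $\Theta\cong V^{-h^\vee-2}(\fg)$ and $gr(\Theta)=\mu^*\CC[J\fg]$.

Let $b\in(\D_X)_{(d)}$ commute with $\C$, and let $F=\phi_d(b)\in\CC[J_nM]$. Let $p_1,\dots,p_r\in\CC[M]^G$ be basic invariants. They are symbols of elements of $\C$, so $p_i(k)F=0$ for all $k\ge0$.

On $M^\circ$ the $dp_i$ span the conormal spaces to the orbits. Their Hamiltonian vector fields thus span the symplectic orthogonals of the orbits, which are the tangent spaces to the fibers of $\mu$. Consequently $F$ is locally constant on the fibers of $J_nM^\circ\to J_n\fg^{reg}$.

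By the last statement of Theorem \ref{KR}, the fiber of $\mu$ over a regular element of $\fa$ is one orbit of its centralizer in $G$. This centralizer is a torus, so the generic fibers of $\mu$, and of $J_n\mu$, are connected. Hence $F=\mu^*F'$ for a rational function $F'$ on $J_n\fg$. Since $J_nM^\circ\to J_n\fg^{reg}$ is smooth and surjective, $F'$ is regular on $J_n\fg^{reg}$. The complement of this set has codimension three, so $F'$ is a polynomial.

Thus $F$ is the symbol of an element of $\Theta$. Subtracting that element from $b$ and using induction on $d$, we find that $b\in\Theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{brst}]
Take $K$ connected. Consider the double complex of relative cochains of $(\fg[t],\fg)$ with values in $C(\D_G)$. It is graded by weight, and it has finitely many nonzero terms in each weight.

Taking Lie algebra cohomology first gives the BRST complex $C(V^{\kappa^*}(\fg))$, in Lie algebra degree zero. Taking BRST cohomology first gives the cochains with values in $\D_X$, by Lemma \ref{exist}. Hence the inclusion $V^{\kappa^*}(\fg)\subset\D_G$ induces an isomorphism of vertex algebras $H^0(C(V^{\kappa^*}(\fg)))\cong\C$. Now apply Theorems \ref{main} and \ref{howe}.
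\end{proof}

\end{document}
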